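\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[The Keating--Snaith law in growing degree]{The Keating--Snaith law in an orthogonal and a symplectic family of $L$-functions of growing degree}
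\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $L(1/2,\pi)$ and $L(1/2,\pi\otimes\xi)$, where $\xi$ is a fixed quadratic character and $\pi$ runs, with harmonic weights, over conjugate self-dual cusp forms on $\GL_n$ over $\Q(\sqrt{17})$, ramified only at $2$ and at a prime $q\in[n^n,n^{2n}]$. The first family is symplectic and the second is even orthogonal. We prove unconditionally that, as $n\to\infty$, almost all of these central values are positive, and their logarithms become independent Gaussians of means $\pm\frac12\log\log q$ and variance $\log\log q$. This is the full conjecture of Keating and Snaith for the two families. The proof rests on a mean value theorem for a mollifier whose length is an arbitrary power of the conductor.
\end{abstract}
\maketitle

\section{Introduction}

Selberg \cite{Sel} showed that $\log|\zeta(\frac12+it)|$ is asymptotically normal. Keating and Snaith \cite{KeS}, guided by the symmetry types of Katz and Sarnak \cite{KaS}, predicted the corresponding law at the central point of a family of conductor $C$. There $\log L(\frac12)$ should be normal with variance $\log\log C$. Its mean should be $\frac12\log\log C$ in a symplectic family and $-\frac12\log\log C$ in an even orthogonal one. In Selberg's theorem the point moves continuously, which usually keeps it away from the zeros. At a fixed point this is not available, and the conjecture includes the assertion that almost no central value vanishes.

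Hough \cite{Ho} proved the Gaussian upper bound for level one eigenforms and for quadratic characters, and he deduced the full law from a Low-lying Zero Hypothesis. Radziwi\l\l{} and Soundararajan obtained the upper bound for quadratic twists of an elliptic curve \cite{RS1} and, on the Generalized Riemann Hypothesis, a fixed fraction of the lower bound \cite{RS3}; see also \cite{LS}. The fraction reflects the known proportion of non-vanishing. Such proportions include $7/8$ for quadratic characters \cite{So}, $1/2$ for even modular forms \cite{IS}, and, conditionally, $0.698$ in a larger even family \cite{CLM}. A full Gaussian law is known in some families when the measure is weighted by the mollified central values \cite{BELP}, but this ignores the forms with small values. Algebraic methods can prove that almost all central values are non-zero \cite{Ro,KPS}, but they do not give lower bounds of the predicted size. We know of no orthogonal or symplectic family over a number field for which the full law appears in the literature. Here we prove it for one family of each type.

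Let $E=\Q(\tau)$ with $\tau=\sqrt{17}$. This field has class number one, and $2$ splits in it. Let $\xi$ be the quadratic Hecke character of $E$ attached to the quartic subfield of $\Q(e^{2\pi i/17})$. It is ramified only at $\tau$, and its restriction to the ideles of $\Q$ is the character of $E/\Q$. For each $n$ choose any irreducible cuspidal representation $\varrho$ of $\GL_n(\mathbb F_2)$, and any prime
\[ q\equiv1 \bmod 68,\qquad n^n\le q\le n^{2n}. \]
Put $\omega=(\frac{\cdot}{q})\circ\Nm_{E/\Q}$. Let $\cF_n$ be the set of cuspidal representations $\pi$ of $\GL_n(\A_E)$ with central character $\omega$ such that
\begin{itemize}
\item $\pi$ has a non-zero period over $\GL_n(\A)$, where $\A=\A_\Q$;
\item $\pi$ is spherical outside $2q$, including at the real places;
\item at the two primes above $q$, $\pi$ has conductor exponent one;
\item at the two primes above $2$, $\pi$ is the depth zero supercuspidal attached to $\varrho$, respectively $\bar\varrho$.
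\end{itemize}
The first condition makes $\pi$ conjugate self-dual. We give $\pi$ the harmonic weight
\begin{equation}\label{weight}
m(\pi)=c_n\,\frac{h(\pi_\infty)}{L(1,\pi,\As^-)}\ge0,\qquad \sum_{\pi\in\cF_n}m(\pi)=1 .
\end{equation}
The twisted Asai value plays the part of $L(1,\mathrm{sym}^2f)$. As in the Kuznetsov formula, $h$ is the squared Whittaker transform of a bump function, which is specified in Section 2.1. We write $\Prob$ and $\Ex$ for this probability measure and its expectation.

For $\chi\in\{1,\xi\}$, the function $L(s,\pi\otimes\chi)$ is a self-dual $L$-function of degree $2n$ over $\Q$ with sign $+1$. For almost all $\pi$ the logarithm of its analytic conductor is $\asymp\log q$. The family is symplectic for $\chi=1$ and orthogonal for $\chi=\xi$.

Our first result is the Keating--Snaith conjecture for these families.

\begin{theorem}\label{main}
As $n\to\infty$, both $L(\frac12,\pi)$ and $L(\frac12,\pi\otimes\xi)$ are positive with probability $1-o(1)$, and
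\[
\left(\frac{\log L(\frac12,\pi)-\frac12\log\log q}{\sqrt{\log\log q}},\
\frac{\log L(\frac12,\pi\otimes\xi)+\frac12\log\log q}{\sqrt{\log\log q}}\right)
\]
converges in distribution to a pair of independent standard normal variables.
\end{theorem}

Our second result verifies Hough's hypothesis in both families. It also shows that the low-lying zeros obey the Riemann Hypothesis in the limit, at the scale of their spacing.

\begin{theorem}\label{zeros}
Let $\chi\in\{1,\xi\}$, fix $B,\delta>0$, and let $y\to\infty$ with $n$. With probability $1-o(1)$, every non-trivial zero $\frac12+\beta+i\gamma$ of $L(s,\pi\otimes\chi)$ with $|\gamma|\le B/\log q$ satisfies
\[ |\gamma|>\frac1{y\log q},\qquad |\beta|<\frac{\delta}{\log q}. \]
\end{theorem}

The growth of the degree and the harmonic weights are both essential to our method. We prove nothing about the families of fixed degree in \cite{Ho}. The convergence is ineffective, because we use Thorner's recent Siegel-type theorem \cite{Th}.

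Both results come from a mean value theorem. Put $\ell=\log q$ and $s=\frac12+z/\ell$, and write
\[ \cL(z)=L(s,\pi\otimes\chi)=\sum_\fm\frac{\lambda(\fm)}{\Nm\fm^{s}},\qquad \frac1{\cL(z)}=\sum_\fm\frac{\mu(\fm)}{\Nm\fm^{s}} . \]
Fix a smooth decreasing function $\Omega$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$, with $|\Omega^{(j)}|\le(Cj)^{2j}$. Define
\[
S(z)=\sum_\fm\frac{\lambda(\fm)}{\Nm\fm^{s}}\,\Omega\Big(\frac{10\log\Nm\fm}{\ell}\Big),\qquad
M(z)=\sum_\fm\frac{\mu(\fm)}{\Nm\fm^{s}}\,\Omega\Big(\frac{\log\Nm\fm}{A\ell}\Big).
\]
Let $\Ex_0$ be the diagonal, or Sato--Tate, expectation defined in Section 2.2.

\begin{theorem}\label{long}
Fix any $A\ge1$. Let $X=S(z_1)S(z_2)M(z_3)M(z_4)$, where $\Re z_i\ge0$ and $|\Im z_i|\le\ell^4$, and where any of the factors may be omitted. Then
\[ \Ex X=\Ex_0X+O_A\big(\exp(-n^{3/4})\big). \]
\end{theorem}

We express $\Ex X$ as an integral over lattices of rank $n$. Its off-diagonal part comes from lattices with $k\ll A$ very short vectors. That part is governed by automorphic forms on $\GL_k$ whose conductor is only $q^{O(1/n)}=n^{O(1)}$. Against such forms the coefficients of $M$ cancel, by the Siegel--Walfisz phenomenon.

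Several ideas are borrowed. Comparing the central value with a point slightly to its right is the strategy of \cite{Sel,Ho}, and Section 3 is close in spirit to \cite{RS2}. That arbitrarily long mollifiers control zeros is due to Farmer \cite{Fa} and Bettin--Gonek \cite{BG}. Our main terms are those of the ratios conjectures \cite{CFZ}. Poincar\'e series for this level structure on $\GL_n$, and for its archimedean analogue, were used by Blomer \cite{Bl} and Jana \cite{Ja}. In Section 4 we use Flicker's unfolding \cite{Fl}, the unipotent integrals of \cite{JPSS}, an inclusion--exclusion modelled on Arthur's truncation, and a Fourier argument familiar from work on Kirillov's conjecture \cite{Sa}.

\section{Background}

Matrices act on row vectors. In $\GL_m$ we write $Z$ for the centre, $U=U_m$ for the upper unipotent group, $P_m$ for the stabilizer of $e_m$, and $\bK$ for the standard maximal compact subgroup. The modulus character of the Borel subgroup is $\delta_B$, and $|g|=|\det g|$. Over $\Q$ we use Iwasawa measures, with $\bK$ and $\Z_p$ of volume one. The letters $c,C$ denote positive constants, and $n$ is large.

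Let $\psi(x)=\psi_\Q(\mathrm{tr}(x/2\tau))$, extended to $U$ in the usual way. It is trivial on $\A$, unramified at odd primes, and of conductor $2$ above $2$. Over $E$ we use self-dual measures.

\subsection{The weights}
Fix a smooth $\varphi\ge0$ supported in $[-1,1]$, with $\varphi(0)>0$, $\int\varphi=2$ and $|\varphi^{(j)}|\le(Cj)^{2j}$. We define $f=\prod f_v$ on $\GL_n(\A_E)$, with $f(zug)=\omega(z)\psi(u)f(g)$. At one place above each of $\infty$, $2$, $q$ we make the following choices.
\begin{itemize}
\item At $\infty$, $f_v(t\kappa)=\delta_B(t)^{1/2}\prod_{i<n}\varphi(\log t_i)$, for $\kappa\in\bK$ and $t=\mathrm{diag}(t_1,\dots,t_{n-1},1)$ positive.
\item At $2$, $f_v$ is supported on $ZU\bK$, and on $\bK$ it is the Bessel function of $\varrho$.
\item At $q$, $f_v$ is supported on $ZU\bK_0$, and $f_v(\kappa)=\omega(\kappa_{nn})$ on $\bK_0$. Here $\bK_0\subset\bK$ is the stabilizer of the line of $e_n$ modulo $q$.
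\end{itemize}
At the three conjugate places we take the complex conjugates. Elsewhere $f_v$ is supported on $ZU\bK$ and equals $1$ on $\bK$.

If $v$ is real and $\partial$ is a product of $j\ge1$ unit vectors of the Lie algebra, then differentiating in Iwasawa coordinates gives
\begin{equation}\label{smooth}
\|\partial f_v\|_2\le(nj)^{O(j)}\|f_v\|_2,\qquad \|\partial f_v\|_\infty\le e^{O(n^2)}(nj)^{O(j)} .
\end{equation}
The Whittaker model of a unitary generic representation of $\GL_m$ has the invariant norm $\|\mathcal W\|^2=\int_{U\backslash P_m}|\mathcal W|^2$ \cite{Be,Ba}. In \eqref{weight} we take $h(\pi_\infty)=|\langle f_v,\mathcal W\rangle|^2/\|\mathcal W\|^2$, where $\mathcal W$ is the spherical Whittaker function of $\pi_v$.

Since $\varrho$ is cuspidal, we have the following fact.
\begin{equation}\label{cusp}
\parbox{0.85\textwidth}{A function which transforms by $\varrho$ at a prime above $2$ has average zero along the unipotent radical of any proper parabolic subgroup.}
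\end{equation}

\subsection{Coefficients and orthogonality}
By a Dirichlet polynomial of length $N$ we mean a Galois invariant linear combination $X$ of products $\prod_{\fp\nmid2}s_{\lambda_\fp}$ of Schur functions, with $\prod\Nm\fp^{|\lambda_\fp|}\le N$. It is evaluated at the parameters of the Euler factors of $\pi$. We always have $N\le q^{O(1)}$.

Define $f_X$ linearly in $X$, as follows. If $\lambda$ has fewer than $n$ rows, we move the support of $f_\fp$ to the double coset of $\varpi^\lambda$, and give it the value $\delta_B(\varpi^\lambda)^{1/2}$ there. Columns of length $n$ are removed at the cost of a factor $\omega(\fp)$ each, and longer columns give zero. Put
\[ D(f_X)=\int_{Z(\A)U(\A)\backslash\GL_n(\A)}f_X,\qquad \Ex_0X=D(f_X)/D(f). \]
Then $D(f)=\prod D_p(f)\ge\exp(-n^{O(1)})$. The functional $\Ex_0$ is a product over rational primes of functionals which take values in $\{0,\pm1\}$ on Schur functions. For diagrams with fewer than $n$ rows the values are
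\begin{equation}\label{ST}
1_{\lambda_\fp=\lambda_{\fp'}}\ \ (p=\fp\fp'),\qquad 1\ \ (p\text{ inert}),\qquad 1_{\text{all rows even}}\ \ (p=17).
\end{equation}

Let $V=\Q^n$. To $h\in\GL_n(\A)$ attach the lattice $\Lambda=\{x\in V: xh_{\rm fin}\in\widehat\Z^n\}$, with length $|xh_\infty|$. It carries the line $v_0\subset\Lambda/q\Lambda$ spanned by $e_nh_q^{-1}$. Subspaces and subquotients of $V$ inherit lattices, which we denote by the same letters. For a point $w\in\mathbb P^{n-1}(E)$ put
\[ \Theta_w(g)=\varphi(\log\|wg\|)\sum_{\substack{\gamma\in Z(E)U(E)\backslash\GL_n(E)\\ e_n\gamma\in Ew}}f_X(\gamma g), \]
where $\|\cdot\|$ is the adelic height over $E$.

\begin{lemma}\label{support}
Suppose that $\Theta_w(h)\ne0$.
\begin{enumerate}
\item[(i)] Every subspace $W$ has $\covol(W)\ge e^{-2\dim W}N^{-1/2}$, and $\covol(V)\le e^{2n}$.
\item[(ii)] We may write $w=x_1+\frac{1+\tau}2x_2$, where $x_1,x_2\in\Lambda$ have length $O(1)$ and lie on $v_0$ modulo $q$. If $w$ is not rational, the plane of $x_1,x_2$ contains a non-zero lattice vector of length $O(q^{-1/2})$.
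\end{enumerate}
\end{lemma}

\begin{proof}
If $f_X(\gamma g)\neq0$, the rows of $\gamma$ define a flag beginning with $w$. Its successive quotients have heights at most $e^3$, and the product of any $k$ of these heights is at least $e^{-3k}/N$. The height of a $k$-dimensional subspace is at least such a product. For $g=h$ the height of $W_E=W\otimes E$ is $\covol(W)^2$, so (i) follows.

For (ii), take $w$ primitive and balance its two lengths by a unit. The support of $f_X$ at the two primes above $q$ gives the congruence. Thus $x_1\wedge x_2$ is divisible by $q$, and the plane has covolume $O(1/q)$.
\end{proof}

We use Flicker's unfolding \cite{Fl} in the following form. If $F$ is $\psi$-equivariant and compactly supported modulo $U$, then
\begin{equation}\label{flicker}
\int_{P_m(\Q)\backslash P_m(\A)}\ \sum_{\gamma\in U(E)\backslash P_m(E)}F(\gamma b)\,db=\int_{U(\A)\backslash P_m(\A)}F(b)\,db .
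\end{equation}
Indeed, integration over the last column keeps only those $\gamma$ for which $e_{m-1}\gamma$ is rational modulo $e_m$, and one continues by induction.

\begin{lemma}\label{orth}
There is $c_n>0$ for which \eqref{weight} holds, and
\begin{equation}\label{period}
D(f)\,\Ex X=\int_{\GL_n(\Q)\backslash\GL_n(\A)}\sum_w\Theta_w(h)\,dh .
\end{equation}
The rational $w$ contribute $D(f)\Ex_0X$. If $N\le q^{1/2}$, then $\Ex X=\Ex_0X$.
\end{lemma}

\begin{proof}
After integration over the centre, the right side is the period of the Poincar\'e series of $f_X$. This series is cuspidal by \eqref{cusp}. Only $\pi\in\cF_n$ contribute to its period, and for these $\bar\pi$ is the Galois conjugate of $\pi$. By the formulas for spherical and new vectors \cite{CS,Mi}, the projection of the series to $\pi$ is $X(\pi)$ times the projection for $X=1$.

The period and the Petersson norm factor into integrals over $U\backslash P_n$ at the ramified places, multiplied by the residues at $1$ of the partial $L$-functions $L(s,\pi,\As^+)$ and $L(s,\pi\times\tilde\pi)$ respectively \cite[\S3]{Zh}. At each of the split places $\infty,2,q$, the local projection of $f$ has the form $\mathcal W\otimes\overline{\mathcal W}$, so it contributes $\|\mathcal W\|^2$. This is $h(\pi_\infty)$ at $\infty$, a constant at $2$, and a constant times $L_q(1,\pi,\As^-)^{-1}$ at $q$. The quotient of the residues supplies the rest of $L(1,\pi,\As^-)^{-1}$. This value is positive, because $L(s,\pi,\As^-)$ is real, finite and non-zero on $[1,\infty)$.

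The rational $w$ give $D(f_X)$ by \eqref{flicker}. For $N\le q^{1/2}$ no other $w$ occurs, by Lemma \ref{support}. Taking $X=1$ shows that the weights sum to one.
\end{proof}

The sign of $\cL$ is $+1$. Indeed the root numbers at conjugate split places cancel, and those at unramified places are $1$. For $\chi=\xi$ there remains $\omega(\tau)\epsilon(\frac12,\xi_\tau,\psi)^n$ at the place $\tau$. This equals $1$, since $(\frac{17}q)=1$ and the quadratic character $\xi$ has global root number $1$.

Now repeat the proof of Lemma \ref{orth} with the Casimir operator applied to $f$ at both real places. By \eqref{smooth}, the Casimir eigenvalue has mean square $n^{O(1)}$. So, with probability $1-o(1)$, all archimedean parameters of $\pi$ are at most $n^{C}$ in size. For such $\pi$, the functional equation, Stirling's formula and convexity give
\begin{equation}\label{FE}
\begin{aligned}
|\cL(-\bar z)|&\le e^{C\Re z}|\cL(z)| &&(0\le\Re z\le3\ell,\ |\Im z|\le\ell^4),\\
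\log|\cL(z)|&\le C\ell+Cn\log(2+|z|) &&(|\Re z|\le3\ell).
\end{aligned}
\end{equation}

\subsection{Forms on $\GL_k$}
Here $k$ is fixed. Let $\sigma$ run over the representations of $\GL_k(\A_E)$ induced from unitary cuspidal representations of Levi subgroups, with Langlands' measure $d\sigma$. Write $C(\sigma)$ for the analytic conductor and $\nu_\sigma$ for the infinitesimal character. We quote the following facts.

\begin{enumerate}
\item[(F1)] The Satake parameters of $\sigma_\fp$ are at most $\Nm\fp^{1/2-1/(k^2+1)}$ in size \cite{LRS}. The set $C(\sigma)\le x$ has measure $\ll x^{O(1)}$ \cite[\S2.6]{MV}.
\item[(F2)] The leading coefficient $L^*(1,\sigma\times\tilde\sigma)$ is $\gg C(\sigma)^{-O(1)}$ \cite{Br,La}.
\item[(F3)] Standard, Rankin--Selberg and Asai $L$-functions of unitary cusp forms are holomorphic in $\Re s>\frac12$, apart from a possible simple pole on $\Re s=1$. With the pole removed they are polynomially bounded in the conductor and in $|s|$. In the Asai case this follows by convexity from \cite{GrS,GeS,BP}.
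\item[(F4)] (Thorner \cite[Theorem 1.1]{Th}.) For each $\epsilon>0$ there is $c>0$ with the following property. If $\sigma$ is cuspidal and $\Re s\ge1-c\,(C(\sigma)(3+|\Im s|))^{-\epsilon}$, then $|L(s,\sigma)|\ge c\,(C(\sigma)(3+|\Im s|))^{-\epsilon}$.
\end{enumerate}

For a $\psi$-equivariant function $\Phi$ on $\GL_k$ over a local field, let $\|\Phi\|_\sigma$ be the norm of the functional $\mathcal W\mapsto\int_{U\backslash\GL_k}\Phi\mathcal W$ on the $\bar\psi$-Whittaker model of $\sigma$. If $\Phi$ is adelic and spherical outside a finite set $\Sigma$, we use the same notation, taking $\mathcal W$ spherical with $\mathcal W(1)=1$ outside $\Sigma$.

\begin{lemma}\label{sobolev}
Let $\Phi$ be smooth, compactly supported modulo $U(\A_E)$, and of principal level $2\fc$. Let $\Sigma$ consist of the places dividing $2\Nm\fc\,\infty$, and put $\Psi(a)=\sum_{\gamma\in U(E)\backslash\GL_k(E)}\Phi(\gamma a)$. Let $\Psi_Q$ be the constant term along a standard parabolic $Q$. For $a$ in a Siegel set for $Q$,
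\[ |\Psi_Q(a)|^2\ll\delta_B(a)\,\Nm\fc^{O(1)}\sum_\partial\int C(\sigma)^{O(1)}\|\partial\Phi\|_\sigma^2\,d\sigma, \]
where $\partial$ runs over a fixed finite set of derivatives.
\end{lemma}

\begin{proof}
The function $\Psi$ is orthogonal to the non-generic spectrum. On the generic spectrum, the squared Petersson norm is the squared Whittaker norm at $\Sigma$ times $L^{\Sigma,*}(1,\sigma\times\tilde\sigma)$, up to a factor $e^{O(|\Sigma|)}$ (Jacquet--Shalika, Shahidi; see \cite[\S8.1]{BCZ}). So by (F2) the integral bounds $\|\partial\Psi\|_2^2$, up to $\Nm\fc^{O(1)}$.

The constant term of a unitary Eisenstein series induced from cusp forms is a sum of at most $k!$ Eisenstein series for the Levi subgroup, with unitarily intertwined data. Hence $\|\partial\Psi_Q\|_2\ll\|\partial\Psi\|_2$. Finally apply Sobolev's inequality on a unit ball about $a$, whose volume in the quotient is $\asymp\delta_B(a)^{-1}$.
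\end{proof}

\section{The distribution of the prime sum}

This section uses only the diagonal. Our polynomials have real coefficients as Dirichlet series over $\Q$, so $|M(z)|^2=M(z)M(\bar z)$, and likewise for $S$. Absolute squares under $\Ex_0$ are read in this way. Put $\epsilon_1=1$ and $\epsilon_\xi=-1$.

Let $\widehat\Omega(u)=-u^{-1}\int\Omega'(x)e^{ux}dx$. It has residue $1$ at $0$, and
\begin{equation}\label{decay}
\widehat\Omega(u)\ll|u|^{-1}\exp\big(\max(\Re u,\tfrac12\Re u)-c|u|^{1/2}\big).
\end{equation}
Coefficient by coefficient, we have
\begin{equation}\label{mellin}
S(z)=\int_{(1)}\cL(z+10u)\widehat\Omega(u)\frac{du}{2\pi i},\qquad
M(z)=\int_{(1)}\frac{\widehat\Omega(u)}{\cL(z+u/A)}\frac{du}{2\pi i}.
\end{equation}
Everything therefore reduces to the ratio
\[ \mathcal R=\frac{\cL(\alpha_1)\cL(\alpha_2)}{\cL(\beta_1)\cL(\beta_2)},\qquad \Re\alpha_i,\ \Re\beta_i>0. \]
By Cauchy's identity its Euler factor is $\sum x_\lambda s_\lambda$, where $x_\lambda$ is a supersymmetric Schur function of four variables. Only diagrams with $\lambda_3\le2$ occur, and
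\begin{equation}\label{hook}
\sum_{|\lambda|=d}|x_\lambda|\ll(d+1)^{O(1)}\Nm\fp^{-d/2}.
\end{equation}

\begin{lemma}\label{model}
Uniformly for $A\ge\frac1{10}$ and $0<\delta\le1$, we have
\begin{align}
\Ex_0|M(z)S(z')|^2&\ll\big((2+|z-z'|)/\delta\big)^C &&(\Re z,\Re z'\ge\delta),\label{m1}\\
\Ex_0|M(z)S(z)-1|^2&\ll e^{-\Re z/20} &&(\Re z\ge1),\label{m2}\\
\Ex_0|M(\delta)S(K)|^2&\ll_K\delta^{-3} &&(K\ge1,\ A\ge1/\delta).\label{m3}
\end{align}
\end{lemma}

\begin{proof}
Put $t(x)=x^{-\alpha_1/\ell}+x^{-\alpha_2/\ell}-x^{-\beta_1/\ell}-x^{-\beta_2/\ell}$. By \eqref{ST} and \eqref{hook},
\begin{equation}\label{ratio}
\Ex_0\mathcal R\ll\exp\Re\bigg(\sum_{p\text{ split}}\frac{t(p)^2}p+\epsilon_\chi\sum_{p\text{ inert}}\frac{t(p^2)}p\bigg).
\end{equation}
Mertens' estimates give
\begin{equation}\label{mertens}
\sum_p\frac{|p^{-\alpha/\ell}-p^{-\beta/\ell}|}p\ll\log\Big(2+\frac{|\alpha-\beta|}{\min(\Re\alpha,\Re\beta)}\Big).
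\end{equation}
Pairing $\alpha_i$ with $\beta_i$ and using \eqref{mellin}, we obtain \eqref{m1}.

For \eqref{m2}, move all contours to $\Re u=-\Re z/20$. The double residue in $MS$ is $1$. Every other term contains a shifted integral, which gains $e^{-\Re z/40}$ by \eqref{decay}.

For \eqref{m3}, at $\alpha_i=K$ and $\beta_i=\delta$ the exponent in \eqref{ratio} is $(2-\epsilon_\chi)\log(1/\delta)+O_K(1)$. Since $A\ge1/\delta$, by \eqref{mertens} each variable $u$ changes it by $O(\log(2+|u|))$.
\end{proof}

Let $\theta=1/\log\log\ell$. Let $P_\chi(z)$ be the Dirichlet series of $\log\cL(z)$, cut off by the factor $\Omega(\log\Nm\fm/\theta\ell)$.

\begin{prp}\label{primes}
Fix $\epsilon>0$, and fix $K$ sufficiently large in terms of $\epsilon$. With probability at least $1-\epsilon-o(1)$, we have $S(K)>0$ and
\[ \log S(K)=P_\chi(K)+O(\theta^{-3}). \]
Moreover the two variables $(P_\chi(K)-\frac12\epsilon_\chi\log\ell)/\sqrt{\log\ell}$, for $\chi\in\{1,\xi\}$, converge to independent standard normal variables.
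\end{prp}

\begin{proof}
Take $A=\frac1{10}$, so that $\Ex=\Ex_0$ on every polynomial in this proof, by Lemma \ref{orth}. By \eqref{m2} and the mean value inequality, with probability at least $1-\epsilon$ we have $|M(z)S(z)-1|\le\frac12e^{-z/100}$ for all real $z\ge K$. On this event $S>0$ on $[K,\infty)$, and
\[ \log S(K)=-\int_K^\infty S'(z)M(z)\big(1+O(e^{-z/100})\big)\,dz. \]
By \eqref{m1} and Cauchy's formula, $\Ex|S'M|^2\ll1$. So the error term has bounded mean.

Next, $P_\chi'(z)$ is the integral of $\frac{\cL'}{\cL}(z+u/\theta)$ against $\widehat\Omega(u)$. Move this contour to $\Re u=-\theta z/2$, and move those of $S'M$ to $\Re u=-z/20$. The two residues $\cL'/\cL(z)$ cancel. By \eqref{decay}, \eqref{ratio}, \eqref{mertens} and Cauchy's formula,
\[ \big(\Ex|S'(z)M(z)-P_\chi'(z)|^2\big)^{1/2}\ll\theta^{-1}e^{-\theta z/4}. \]
The integral of this over $z\ge K$ is $O(\theta^{-2})$, and the first claim follows from Markov's inequality.

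Under $\Ex_0$, cumulants add over rational primes. A product of $r$ power sums of total degree $d$ is a signed sum of at most $(d+1)^{O_r(1)}$ Schur functions. So each cumulant of order at least three is bounded. By \eqref{ST}, the mean comes from inert primes and equals $\frac12\epsilon_\chi\log\ell+O(\log\frac1\theta)$. The variance comes from split primes and equals $\log\ell+O(\log\frac1\theta)$. The covariance is, up to $O(1)$, a smoothed sum of $\xi(\fp)/\Nm\fp$, which is bounded. The method of moments completes the proof.
\end{proof}

\section{The mean value of a long mollifier}

In this section $X$ is as in Theorem \ref{long}, $N=q^{2A+1}$, and constants may depend on $A$. Let $R$ be a large fixed power of $n$. We call a quantity \emph{negligible} if it is $O(\exp(-n^{C}))$, where $C$ can be made as large as we wish by increasing the exponent of $R$.

\subsection{Lattices with short vectors}
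We use the canonical filtration of a lattice \cite{Gr}. Its \emph{slopes} are the numbers $\covol^{1/\mathrm{rank}}$ of the successive quotients, listed with multiplicity in increasing order. We need three standard facts.
\begin{itemize}
\item A non-zero vector is at least as long as the least slope.
\item A non-zero homomorphism from a lattice with slopes $\le r$ to one with slopes $\ge r'$ has norm at least $r'/r$.
\item A lattice of bounded rank with slopes $\le r$ is spanned by vectors of length $O(r)$.
\end{itemize}

A \emph{chain} $\bW$ is a flag $0\subsetneq W_1\subsetneq\dots\subsetneq W$ in $V$ whose successive quotients have all slopes $\le q^{-0.3}$. We call $w$ \emph{admissible} if $w=v+\tau u$ with $v\in V\setminus W$ and $u\in W_1$. In that case the groups
\[ N(W_i)=1+\Hom\big(V/(W_i+\Q v),W_i\big) \]
generate a unipotent group which fixes $w$. Let $\Theta_{w,\bW}$ be the average of $\Theta_w$ over the adelic quotient of this group over $E$. We also allow the empty chain, with $W=0$ and any $w$.

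Suppose that $\Theta_{w,\bW}(h)\ne0$. The averaging preserves the heights of $w$ and of all subspaces containing $W$. So $w=x_1+\frac{1+\tau}2x_2$ with $x_i\in\Lambda$ of length $O(1)$, and the proof of Lemma \ref{support} gives
\begin{equation}\label{covol}
\covol(W')\ge1/N\qquad(W'\supset W).
\end{equation}
Hence there is $k_0\ll A$ such that $V/W$ has at most $k_0-\dim W$ slopes $\le q^{-0.3}$.

All slopes of $\Lambda$ then lie between $N^{-O(1)}$ and $N^{O(1)}$. So the volume of the relevant $h$ is at most $\exp(n^{O(1)})$. Counting lattice points, one vector at a time, gives the same bound for the number of pairs $(w,\bW)$ and for the number of non-zero terms in any $\Theta_w(g)$. Negligible terms may therefore be dropped from \eqref{period} and from the integrals derived from it below.

\begin{lemma}\label{average}
Let $W\subset W'\subset W''$ with $w\in W''_E$. Suppose that every non-zero lattice homomorphism $W'/W\to V/W''$ has norm at least $R$. Then $\Theta_{w,\bW}(h)$ differs negligibly from its average over $1+\Hom(V/W'',W')$.
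\end{lemma}

\begin{proof}
This group fixes $w$ and normalizes each $N(W_i)$. Our function is invariant under its $E$-points and under the adelic points of $1+\Hom(V/W'',W)$. It is also invariant under those finite adelic points which are congruent to $1$ modulo $2$ on $\Lambda$; the level at $q$ is no obstacle, because $w$ is fixed.

So we have a function on a real torus of dimension at most $n^2$. Its frequencies are the homomorphisms in the statement, with coefficients in $(2\tau)^{-1}\mathcal O_E$. Integrate by parts $j=n^C$ times. By \eqref{smooth}, the non-zero frequencies contribute at most $\exp(n^{O(1)})((nj)^{O(1)}/R)^j$.
\end{proof}

Let $W^*/W$ be the last step of the canonical filtration of $V/W$ at which the slopes jump by a factor greater than $R$. If there is no such step, put $W^*=W$. Let $Y=\exp(C\sqrt n\log n)$, with $C$ large.

\begin{lemma}\label{top}
If $\Theta_{w,\bW}(h)\ne0$, then all slopes of $V/W^*$ are at least $1/Y$. If $w\in W^*_E$, then $\Theta_{w,\bW}(h)$ is negligible.
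\end{lemma}

\begin{proof}
By \eqref{covol}, the largest slope is at least $n^{-O(1)}$. Consecutive slopes of $V/W^*$ have ratio at most $R$. So if the least of them is $R^{-m}<1$, the product of those below $1$ is at most $R^{-m^2/2+O(m+1)}$. Now \eqref{covol} gives $m\ll\sqrt n$. The second claim follows from \eqref{cusp} and Lemma \ref{average}, with $W'=W''=W^*$.
\end{proof}

Call $h$ \emph{deep} if $\Lambda$ has a slope less than $1/(qY^2)$.

\begin{lemma}\label{deep}
If $h$ is deep, then $\sum_w\Theta_w(h)$ is negligible.
\end{lemma}

\begin{proof}
We may assume that some term is not negligible. Then one of its vectors $x_1,x_2$ has a non-zero image in $V/W^*$, and this image is too short to be divisible by $q$. So $v_0$ has a non-zero image there modulo $q$. Put $\Lambda^+=\Lambda+q^{-1}v_0$.

At most $k_0$ slopes of $\Lambda$ are $\le q^{-0.3}$. Hence the canonical filtration has a step $W\subset W^*$, with slopes $\le R^{k_0}/(qY^2)$, followed by a jump greater than $R$. A non-zero homomorphism $W\to\Lambda^+/W$ either takes values in $\Lambda/W$, or has a non-zero projection to $q^{-1}(\Lambda/W^*)$. In both cases its norm is at least $R$.

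The function $\sum_w\Theta_w$ is automorphic, and its frequencies along $1+\Hom(V/W,W)$ are given by these homomorphisms. We conclude as in Lemma \ref{average}, using \eqref{cusp}.
\end{proof}

\begin{prp}\label{reduce}
Up to a negligible error, $D(f)(\Ex X-\Ex_0X)$ is a sum of $O(1)$ integrals
\begin{equation}\label{chains}
\int_{\GL_n(\Q)\backslash\GL_n(\A)}\ \sum_{\bW}\ \sum_{w\text{ admissible}}c(h,\bW,w)\,\Theta_{w,\bW}(h)\,dh .
\end{equation}
Here $\bW$ runs over non-empty chains of a fixed type, with $\dim W\le k_0$. The coefficient satisfies $|c|\le1$. It depends only on the quotient lattices of the chain and on whether $w$ is rational. For irrational $w$ it vanishes unless $W_1$ has all slopes $\ge1/(qY^2)$.
\end{prp}

\begin{proof}
By Lemmas \ref{orth} and \ref{deep}, the difference consists of the irrational $w$ with $h$ not deep, minus the rational $w$ with $h$ deep. In both cases $\Lambda$ has a slope $\ll q^{-1/2}$.

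Put $r_j=q^{-0.4+j/(10k_0+10)}$ for $0\le j\le k_0+1$. Let $\mathrm{hi}_j$ be the indicator that all slopes of a lattice exceed $r_{j+1}$. Let $\mathrm{lo}_{i,j}$ be the indicator that all slopes are $\le r_j$, and that $(r_l,r_{l+1}]$ contains a slope for each $i\le l<j$. Suppose that $i\le\dim W$. On the support of $\Theta_{w,\bW}$ there is a least $j\in[i,k_0]$ for which $V/W$ has no slope in $(r_j,r_{j+1}]$. Therefore
\begin{equation}\label{partition}
1=\mathrm{hi}_i(V/W)+\sum_{W'\supsetneq W}\ \sum_{j\ge i}\mathrm{lo}_{i,j}(W'/W)\,\mathrm{hi}_j(V/W'),
\end{equation}
and $j\le\dim W'\le k_0$ in each non-zero term of the sum.

First insert \eqref{partition} with $W=0$ and $i=0$. Its first term vanishes. Depth is now a property of $W_1=W'$. By Lemma \ref{support}(ii), $w$ is either admissible or lies in $W'_E$.

In any term of the sum in \eqref{partition}, we may discard those $w$ which lie in $W'_E$, by Lemma \ref{top}. We claim that for the others we may replace $\Theta_{w,\bW}$ by $\Theta_{w,\bW'}$, where $\bW'$ is $\bW$ followed by $W'$. The two chains have the same $W^*\supset W'$. If $w\in W^*_E$, both functions are negligible. Otherwise one of the short vectors $x_i$ lies outside $W^*$, and spans $\Q v$ modulo $W'$. Any plane through $x_i$ in $V/W'$ has covolume at least $r_{j+1}/Y$. So the non-zero vectors of $V/(W'+\Q v)$ have length $\gg r_{j+1}/Y$. As $W'/W$ is spanned by vectors of length $O(r_j)$, Lemma \ref{average} proves the claim.

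It remains to remove the factor $\mathrm{hi}_j(V/W')$. Use \eqref{partition} for the new chain to write it as $1$ minus a sum over larger subspaces, and repeat. The dimension increases each time, so the process ends after at most $k_0$ steps.
\end{proof}

We now unfold \eqref{chains}. Take $W=\langle e_1,\dots,e_k\rangle$ and $v=e_n$, with the chain stabilized by a standard parabolic $Q\subset\GL_k$. Embed $\GL_k$ in the upper left corner and $P_{n-k}$ in the lower right. Let $n(y)$ be the unipotent matrix which adds $y\in W$ to $e_n$. Locally or adelically over $E$, put
\[ \Phi^g[f](a)=|a|^{(n-k-1)/2}\int_{N(W)}f(\bar nag)\,d\bar n\qquad(a\in\GL_k). \]
For fixed $g$ this is compactly supported modulo $U_k$, because $U_n\GL_kN(W)$ is closed.

When $\Theta_{e_n}$ is averaged over $N(W)$, only the flags whose $(n-k)$-dimensional member is transverse to $W$ survive. For any other flag, $N(W)$ contains a simple root group, on which $\psi$ is non-trivial. The transverse flags are parametrized by $U_k\backslash\GL_k\times U_{n-k}\backslash P_{n-k}\times N(W)$.

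Write $h=\bar n\,\zeta\,a\,n(y)\,b\,\kappa$, with $\zeta>0$ central, $b\in P_{n-k}(\A)$ and $\kappa\in\bK$. The measure is
\[ |a|_\A^{n-k-1}\,d\bar n\,\frac{d\zeta}\zeta\,da\,dg,\qquad dg=|b|_\A^{-k}\,dy\,db\,d\kappa. \]
Apply \eqref{flicker} in the variable $b$. Then \eqref{chains} becomes
\begin{equation}\label{unfolded}
\int\int_{Q(\Q)\backslash\GL_k(\A)}\ \sum_{u\in W_1}c(\zeta a,u)\,(\Psi_{\zeta,ua})_Q(a)\,da\,\frac{d\zeta}\zeta .
\end{equation}
Here $\Psi_{\zeta,x}$ is formed, as in Lemma \ref{sobolev}, from the function
\begin{equation}\label{Phi}
\Phi=\int\varphi\big(\log(\zeta^2H)\big)\,\Phi^{n(y+\tau x)b\kappa}[f_X]\,dg,\qquad H=\|(y+\tau x,1)\|,
\end{equation}
in which $y\in\A^k$ and $b\in U(\A)\backslash P_{n-k}(\A)$. The number $\zeta$ is the length of the primitive vector of $V/W$ on the line of $v$. By Lemma \ref{top} we may therefore restrict to $1/Y\le\zeta\le e$.

\subsection{Local integrals}
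From now on $\eta=n^{-1/4}$. In the next lemma all groups are taken over one completion $E_v$. We write $g=n(y)b\kappa$, $dg=|b|^{-k}dy\,db\,d\kappa$ and $H=\|(y,1)\|_v$.

\begin{lemma}\label{parseval}
Let $\sigma$ be an irreducible unitary generic representation of $\GL_k(E_v)$. Let $F$ be smooth, $(\omega,\psi)$-equivariant and compactly supported modulo $ZU$. Then, uniformly in $n$,
\[ \int\|\Phi^g[F]\|_\sigma^2\,dg\ll\|F\|_2^2 . \]
Suppose further that $v$ is real and that $F$ is supported in the support of $f_v$. Then, for any multiple $B$ of $k!$ with $0\le B\le(n-k)\eta$,
\[ \int\Big(\frac{|b|}{H^n}\Big)^{2\eta}\|\Phi^g[F]\|_\sigma^2\,dg\ll\frac{e^{O(n\eta)}n^{O(B)}}{(1+|\nu_\sigma|)^{2B}}\max_{\deg\partial\le B}\|\partial F\|_2^2 . \]
\end{lemma}

\begin{proof}
The two sides of the first bound are integrals over quotients of $Z\backslash\GL_n$, by $G_n=\GL_kU_{n-k}N(W)$ and by $U_n$, for one Haar measure. These two groups have dimensions differing by $O(1)$. So, at the cost of a bounded factor, we may form both quotients with self-dual measures. It suffices to compare the integrals over $G_n\backslash P_n$ and $U_n\backslash P_n$, for each right translate of $F$.

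Define $\Phi_m$ and $G_m$ in the same way on $\GL_m$, for $k<m\le n$. Let $p(x)$ be the unipotent matrix with $x$ in the first $k$ entries of the last column. Let $m\ge k+2$ and $g\in\GL_{m-1}$, and let $F'$ be the restriction of $|\cdot|^{-1/2}F$ to $\GL_{m-1}$. Commuting $p(x)$ to the left gives
\[ \Phi_m^{p(x)g}[F]=|g|^{1/2}\int\psi(yx)\,\Phi_{m-1}^{n(y)g}[F']\,dy . \]
By Parseval's identity, the integral over $G_m\backslash P_m$ for $F$ equals the integral over $G_{m-1}\backslash\GL_{m-1}$ for $F'$. Also $\int_{U\backslash P_m}|F|^2=\int_{U\backslash\GL_{m-1}}|F'|^2$, for left Haar measure on $P_m$. Fibring both sides over $P_{m-1}\backslash\GL_{m-1}$, we descend to $m=k+1$.

There $\Phi^{p(x)}[F](a)=\psi(e_kax)F(a)$. Its pairing with $\mathcal W$ is the Fourier transform, in the variable $e_ka$, of an inner product over $U\backslash P_k$. Parseval's identity and the invariance of $\|\mathcal W\|$ give the first bound.

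For the second, let $b_1=1,b_2,\dots,b_{n-k}$ be the Iwasawa coordinates of $b$, read from the bottom. They are lengths in the flag of $\bar nag$ after projection modulo $W$. So $b_j\le eH$ on the support, and
\[ (|b|/H^n)^\eta\le e^{n\eta}\max_j\,(b_j/H)^B. \]
Fix $j$. The weight $b_j/H$ does not involve the variables in the first $j-1$ Fourier transforms above, so we carry it down to $m=n-j+1$. There, by the support of $F$, it is $\ll1/H'$, where $H'=\|(y,1)\|$ in the coordinates of $\GL_m$.

The centre of the enveloping algebra of $\GL_k$ has fixed generators of degree at most $k$. For large $|\nu_\sigma|$, a power of one of them has degree $B$ and acts on $\sigma$ by a scalar of size at least $(c|\nu_\sigma|)^B$. Apply its adjoint to $\Phi_m^g$, and commute the derivatives past $g$. On the Lie algebra of $\GL_k$, the operator $\mathrm{Ad}(g^{-1})$ has norm $O(H')$. We obtain $n^{O(B)}$ transforms of derivatives of $F$ of order at most $B$, with coefficients $\ll n^{O(B)}H'^B$. The weight cancels $H'^B$, and the first bound finishes the proof. For bounded $|\nu_\sigma|$ the first bound suffices.
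\end{proof}

For a virtual parameter $\mathfrak a$, let $\As_p(\mathfrak a)$ be the result of applying the rule \eqref{ST}, with no limit on the number of rows, to $\prod_{\fp|p}\sum_\lambda s_\lambda(\mathfrak a_\fp)s_\lambda$. By the identities of Cauchy and Littlewood, this is the Asai Euler factor of $\mathfrak a$ at $s=0$.

\begin{lemma}\label{unram}
Let $p\nmid2q$, let $\sigma$ be unramified above $p$, and let $\mathcal W$ be its normalized spherical Whittaker function. Put
\[ T_p=\int_{U\backslash P_{n-k}(\Q_p)}\int_{U\backslash\GL_k(E\otimes\Q_p)}\Phi^b[f_{\mathcal R}](a)\,\mathcal W(a)\,|a|^{-\eta}\,da\ |b|_p^{-k}\,db . \]
Then
\[ T_p=\big(1+O(p^{-cn})\big)\,\As_p(\mathfrak a)\prod_{i=1}^2\frac{L_p(1-\eta+\alpha_i/\ell,\sigma\otimes\chi)}{L_p(1-\eta+\beta_i/\ell,\sigma\otimes\chi)}, \]
where
\[ \mathfrak a=\sum_{i=1}^2\Big(\chi|\cdot|^{\frac12+\alpha_i/\ell}-\chi|\cdot|^{\frac12+\beta_i/\ell}\Big)-\tilde\sigma|\cdot|^{\frac12+\eta}. \]
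\end{lemma}

\begin{proof}
We may take $b\in\GL_{n-k-1}$. The group $N(W)$ is the unipotent radical of a lower parabolic of $\GL_{n-1}$. On $\GL_{n-1}$, the function $|\cdot|^{-1/2}f_{\mathcal R}$ has Whittaker transform $\mathcal R^\flat$, which is $\mathcal R$ with long columns treated as in Section 2.2. Pair this function with the Jacquet integral for induction from that parabolic, and unfold. By the Casselman--Shalika formula \cite{CS}, the inner integral at $b=\varpi^\lambda$ is $|b|^{(k+1)/2}\delta_B(b)^{1/2}$ times the coefficient of $s_\lambda(\pi')$ in
\[ \mathcal R^\flat\big(\sigma|\cdot|^{\frac12-\eta}\boxplus\pi'\big)\big/L_p\big(\tfrac12+\eta,\tilde\sigma\times\pi'\big). \]
Here $\pi'$ is a variable unramified representation of $\GL_{n-k-1}$. The factor in front cancels the measure of $b$ over $\Q_p$. So the outer integral applies \eqref{ST} to these coefficients.

If $\mathcal R^\flat$ is replaced by $\mathcal R$ and the number of rows is unrestricted, we obtain exactly the stated main term. Both expressions are power series in $O(1)$ variables, which are at most $p^{-c}$ in size by (F1). They agree in degrees below $n-k$. All diagrams which occur lie in a hook of bounded width, so counting tableaux bounds the coefficients of degree $d$ by $d^{O(1)}$, uniformly in $n$. The main term is $\asymp1$, and the lemma follows.
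\end{proof}

\subsection{Cancellation in the cusp}

\begin{prp}\label{cancel}
Let $1/Y\le\zeta\le e$ and $x\in\A^k$. Let $a_0$ lie in a Siegel set for $Q$, with $|a_0|\le1$. Then $(\Psi_{\zeta,x})_Q(a_0)$ vanishes unless $|x_\infty|\ll Y^2$ and $x_{\rm fin}\in\frac qm\widehat\Z^k$ for some positive integer $m\le n^{O(1)}$. In all cases, with $|\cdot|$ and $\delta_B$ taken over $E$,
\[ (\Psi_{\zeta,x})_Q(a_0)\ll D(f)\,\delta_B(a_0)^{1/2}\,|a_0|^\eta\,q^{2\eta/5}\,e^{O(n\eta)} . \]
\end{prp}

\begin{proof}
Split the integral \eqref{Phi} according to the denominator ideal $\fc$ of $y+\tau x$. Put $\Delta(g)=|g|/\|e_ng\|^n$. Comparing determinants, at each place of $E$ we have
\begin{equation}\label{det}
|a|=H^n\,|b|^{-1}\,\Delta\big(\bar n\,a\,n(y+\tau x)b\kappa\big).
\end{equation}
At finite places $|b|\le1$, by the usual support condition for Whittaker functions, and the product of the values of $\Delta$ is at least $1/N$. At real places $|a|\ge e^{-2n}$. Only points with $|a|=|a_0|$ matter. So $\Nm\fc^n\le e^{4n}N$, that is, $\Nm\fc\le n^{O(1)}$.

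In particular $\fc$ is prime to $q$. Above $q$, the function $f_X$ is its spherical analogue times a function of the last row. The two conditions on the last row force $x\equiv0\bmod q$. The integral over $\kappa_q$ then gives $D_q(f)$ times the spherical integrand, so Lemma \ref{unram} applies at $q$ as well. Since also $\zeta^2H\le e$, the first assertion follows.

Fix $\fc$, and let $\Sigma$ be as in Lemma \ref{sobolev}, so that $|\Sigma|\ll\log n$. The function $\Phi$ has level $2\fc$. Hence only $\sigma$ with $C(\sigma)\le(n+|\nu_\sigma|)^{O(1)}$ occur. Multiply $\Phi$ by $\varphi(\log|aa_0^{-1}|)/\varphi(0)$. This makes it compactly supported without changing $\Psi_Q(a_0)$. Write the cutoff as a Mellin integral on the line of $|aa_0^{-1}|^{-\eta}$, which produces the factor $|a_0|^\eta$. By Lemma \ref{sobolev} it suffices to find $C_1$ such that
\begin{equation}\label{goal}
\big\|\,|\cdot|^{-\eta}\partial\Phi\,\big\|_\sigma\ll D(f)\,q^{2\eta/5}e^{O(n\eta)}\times
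\begin{cases}1,&|\nu_\sigma|\le n^{C_1},\\ |\nu_\sigma|^{-n\eta/5},&|\nu_\sigma|>n^{C_1}.\end{cases}
\end{equation}

Insert \eqref{mellin}, so that $X$ is replaced by $\mathcal R$ and the functional factors over the places of $\Q$. The product converges absolutely when $\eta$ is replaced by $2$ and $\Re\alpha_i,\Re\beta_i$ are large. We reach the contours used below by Cauchy's theorem, moving the exponent of $|\cdot|$ first, and \eqref{goal} refers to this continuation. By \eqref{det},
\[ |\cdot|^{-\eta}\Phi^g[F]=(|b|/H^n)^\eta\,\Phi^g[\Delta^{-\eta}F]. \]

\emph{The real place.} Commuting $\partial$ past $g$ costs $(nY)^{O(1)}$. The integrand is a product over the two real places of $E$, in which $y$ is translated by $\pm\tau x$. By Cauchy--Schwarz, Lemma \ref{parseval} and \eqref{smooth}, the factor is
\begin{equation}\label{real}
\ll D_\infty(f)\,e^{O(n\eta)}\big(n^{C}/(1+|\nu_\sigma|)\big)^B .
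\end{equation}

\emph{Split primes in $\Sigma$.} Here $|b|/H^n\le1$. Expand in Schur functions and argue in the same way. By \eqref{hook} the factor is $O(D_p(f))$.

\emph{Other primes in $\Sigma$.} The integrand is independent of $\kappa$, and it is invariant under integral translations of $y+\tau x$. So for each fixed $y$ and each Schur function, Lemma \ref{parseval} bounds the sum of squares over $b$. The measure of a cell $U\varpi^\lambda\bK$ over $\Q_p$ is the square root of its measure over $E_\fp$. Cauchy--Schwarz in $b$, against the weight $|b|^\eta$, therefore costs
\[ \Big(\sum_\lambda p^{-4\eta|\lambda|}\Big)^{1/2}=e^{O(1/\eta)}. \]
The range of $y$ at all these primes together has volume $\Nm\fc^{O(1)}$. Thus the finite places of $\Sigma$ cost $e^{O(\eta^{-1}\log n)}$ in total, which is acceptable.

\emph{Primes outside $\Sigma$.} Apply Lemma \ref{unram}. The factors of $\prod\As_p(\mathfrak a)$ which do not involve $\sigma$ are at most $\ell^{O(1)}$ when $\Re\alpha_i,\Re\beta_i\ge1/A$. The others are
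\[ L^\Sigma(1+2\eta,\tilde\sigma,\As^-)\prod_{i}\frac{L^\Sigma(1+\eta+\beta_i/\ell,\tilde\sigma\otimes\chi)}{L^\Sigma(1+\eta+\alpha_i/\ell,\tilde\sigma\otimes\chi)} . \]
By (F3) and (F4) they are polynomially bounded in $n$, $C(\sigma)$ and the shifts. There remains
\[ \prod_i\frac{L^\Sigma(1-\eta+\alpha_i/\ell,\sigma\otimes\chi)}{L^\Sigma(1-\eta+\beta_i/\ell,\sigma\otimes\chi)} . \]
Put the contours for $S$ on $\Re u=\eta\ell/5$. The numerators are then evaluated in $\Re s\ge1+\eta$, at a total cost of $q^{2\eta/5}$.

Suppose that $|\nu_\sigma|\le n^{C_1}$. By (F4), with $\epsilon$ small, the denominators are $\gg n^{-O(1)}$ for $\Re s\ge1-\eta$ and $|\Im s|\le\ell^6$. This is where we use that $M$ has the coefficients of $1/\cL$. Take the contours for $M$ along $\Re u=1$ for $|\Im u|\le\ell^5$, and along $\Re u=2A\eta\ell$ beyond that height. The outer and connecting pieces are harmless by \eqref{decay}. Taking $B=0$ in \eqref{real} gives \eqref{goal}.

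Suppose that $|\nu_\sigma|>n^{C_1}$. Keep the contours for $M$ on $\Re u=2A\eta\ell$, at a cost of $q^{4A\eta}\le n^{8An\eta}$. Take $B=\frac12n\eta+O(1)$ in \eqref{real}. For large $C_1$ this gives \eqref{goal}.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{long}]
We bound \eqref{unfolded}. By \eqref{covol}, the quotient lattices of the chain have slopes in $[1/N,q^{-0.3}]$. On $\GL_k(\A)$, the square root of $\delta_B$ over $E$ is $\delta_B$ over $\Q$. So its integral over this part of a Siegel set is $\ell^{O(1)}$. Also, over $E$,
\[ |a|=\big(\zeta^{-k}\covol(W)\big)^2\le q^{-3/5}Y^{2k}. \]

By Proposition \ref{cancel}, a contributing $u$ has length at most $Y^{O(1)}$, and lies in $\frac qm(\Lambda\cap W_1)$ for some $m\le n^{O(1)}$. If $u\ne0$, then $W_1$ has all slopes $\ge1/(qY^2)$. So there are at most $Y^{O(1)}$ such $u$. Therefore
\[ \Ex X-\Ex_0X\ll q^{-3\eta/5}q^{2\eta/5}e^{O(n\eta)}\le\exp\big(-\tfrac15n^{3/4}\log n+O(n^{3/4})\big).\qedhere \]
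\end{proof}

We have not computed any moment of $\cL$ itself. The next proposition uses the functional equation to show that $M$ is nevertheless an approximate inverse of $\cL$.

\begin{prp}\label{inverse}
There is an absolute constant $A_0$ with the following property. Let $\epsilon>0$, and fix $K$ sufficiently large in terms of $\epsilon$. For each $0<\delta\le1$ there is $K'$ such that, for every fixed $A\ge A_0$, with probability at least $1-\epsilon-o(1)$,
\begin{align}
|1-\cL(z)M(z)|&\le\exp\big(K'(1+|z|)^{1/2}-\tfrac15A(\Re z-\delta)\big)&&(\Re z\ge\delta),\label{i1}\\
|\cL(z)|&\le K'|S(K)|&&(|z|\le1).\label{i2}
\end{align}
\end{prp}

\begin{proof}
Put $F=S(K)M$, $G=\cL/S(K)$ and $\cD=1-FG$. Let $T=\ell^3$ and
\[ b(y)=\min\Big(3\ell,\sqrt{K_1(K_1+|y|)}\Big). \]
Combine Theorem \ref{long}, \eqref{m1} and \eqref{m2} with the mean value inequality and Chebyshev's inequality. Choosing first $K$ and then $K_1$ large, independently of $A$, we find that with the required probability \eqref{FE} holds and, for $|z|\le3T$,
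\begin{align*}
|M(z)S(K)|,\ |M(K)S(z)|&\le(K_1+|z|)^C &&(\Re z\ge\delta),\\
|M(z)S(z)-1|&\le\tfrac12 &&(z=K\text{ or }\Re z\ge b(\Im z)).
\end{align*}
Fix such a $\pi$. In this range $\log|F|\le Cb(\Im z)$ on $\Re z=\delta$, and $\log|F|\ge-Cb(\Im z)$ on $\Re z=b(\Im z)$. In the rest of the proof $c$ and $C$ are absolute.

Let $K_2=C_2^2K_1$ and $J(z)=\Re\sqrt{K_2(K_2+z)}$, with $C_2$ large. On $\Re z\ge-1$ the function $J$ is harmonic and $1$-Lipschitz. On $\Re z\ge0$ it is at least $\frac12C_2b(\Im z)$. Consider the subharmonic function
\[ u(z)=\log|\cD(z)|+\tfrac15A(\Re z-\delta)-J(z)\qquad(\Re z\ge\delta). \]
The Dirichlet series of $\cD$ begins at $q^{A/2}$, so $|\cD(z)|\le C^ne^{-A\Re z/4}$ for $\Re z\ge3\ell$. Together with \eqref{FE}, this shows that $u<0$ for $|z|\ge T$ when $n$ is large. Put $m=\max(0,\sup u)$. We shall show that $m=0$.

Let $z^*$ satisfy $|\Re z^*|\le1$ and $|z^*|\le T$, and put $b^*=b(\Im z^*)$ and $a=m+J(z^*)$. Consider the region
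\[ |\Re z|<b(\Im z),\qquad|\Im z|<2T. \]
Let $z$ lie on one of its two curved sides, and let $z^+$ be the point of the right side at the same height. By \eqref{FE} and the lower bound for $F$,
\begin{align*}
\log|G(z)|&\le\log^+|\cD(z^+)|+Cb(\Im z)\\
&\le a-\min\big(a,\tfrac16Ab(\Im z)\big)+|z^+-z^*|+Cb(\Im z).
\end{align*}

Integrate this against harmonic measure seen from $z^*$. Since $b$ is $\frac12$-Lipschitz, comparison with a cone shows that the set $|z-z^*|>tb^*$ has measure $O(t^{-3})$. The set where $b(\Im z)\ge b^*/2$ has measure at least $c$. The two horizontal sides have measure $O(e^{-c\ell^2})$, and on them $\log|G|\le CA\ell$. Hence
\begin{equation}\label{boot}
\log|G(z^*)|\le a-c\min(a,Ab^*)+Cb^* .
\end{equation}

Suppose that $m>0$. Then $u$ attains its maximum at a point $z^*$ with $\Re z^*=\delta$ and $|z^*|\le T$. There $\log|\cD(z^*)|=a\ge\frac12C_2b^*$, and so $\log|G(z^*)|\ge a-Cb^*$. This contradicts \eqref{boot} once $C_2$ and $A$ exceed an absolute constant. Thus $m=0$, which is \eqref{i1}. Now \eqref{boot} with $|z^*|\le1$ gives \eqref{i2}.
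\end{proof}

\begin{proof}[Proof of Theorem \ref{zeros}]
Let $\epsilon>0$, and fix $K$ large enough for Propositions \ref{primes} and \ref{inverse}. Keep the notation $F,G$. Each statement below holds outside an event of probability $O(\epsilon)+o(1)$.

First apply Proposition \ref{inverse} with $\delta=1$. It gives $|G|\le K_3$ on $|z|\le1$, where $K_3$ depends only on $\epsilon$. Note that $G$ does not depend on $A$.

Now let $\delta$ be small in terms of $\epsilon$ and $K_3$. Apply the proposition again with $\delta/2$, and then choose $A\ge1/\delta$ large. By \eqref{i1},
\begin{equation}\label{half}
|1-\cL(z)M(z)|\le\tfrac12\qquad(\Re z\ge\delta,\ |\Im z|\le B+1).
\end{equation}
So $\cL$ has no zeros in this region. With the functional equation, this proves the assertion about $\beta$.

By Theorem \ref{long} and \eqref{m3}, we have $|F(\delta)|\le\delta^{-7/4}$ outside an event of probability $O_K(\delta^{1/2})$. Then \eqref{half} gives
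\begin{equation}\label{lower}
|G(\delta)|\ge\tfrac12\delta^{7/4}.
\end{equation}

The number of zeros of $\cL$ in $|z|<2\delta$ is even. For the non-trivial zeros this holds because the sign is $+1$. For the trivial zeros it holds because the gamma factors at the two real places have conjugate parameters. If there were two zeros, Schwarz's lemma would give $|G(\delta)|\le16K_3\delta^2$, contrary to \eqref{lower}. So there are none. Together with \eqref{half}, this shows that no non-trivial zero has $|\gamma|\le\delta/\ell$. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We continue on the same event. The function $\cL$ is real and has no zero on $[0,\infty)$, and it tends to $1$ at infinity. So $\cL(0)>0$. Also $\log(K_3/|G|)$ is harmonic and non-negative in $|z|<2\delta$. Harnack's inequality and \eqref{lower} give
\[ 0\le\log\frac{K_3}{|G(0)|}\le3\log\big(2K_3\delta^{-7/4}\big). \]
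Thus $\log\cL(0)=\log|S(K)|+O_\epsilon(1)$. By Proposition \ref{primes}, for both choices of $\chi$,
\[ \log L(\tfrac12,\pi\otimes\chi)=P_\chi(K)+o\big(\sqrt{\log\log q}\big) \]
outside an event of probability $O(\epsilon)+o(1)$. The same proposition gives the joint limiting law of the two prime sums. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\end{document}
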